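\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\STAT}{\mathrm{STAT}}
\newcommand{\Sold}{\mathrm{Sold}}
\newcommand{\Left}{\mathrm{Left}}
\newcommand{\Rand}{\mathrm{Rand}}
\newcommand{\Rev}{\mathsf{Rev}}
\newcommand{\Util}{\mathsf{Util}}
\newcommand{\Wel}{\mathsf{Welfare}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\title{Universally Truthful Auctions for Subadditive Buyers\\ with and without Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We design universally truthful mechanisms for welfare maximization with $m$ items and $n$ \emph{subadditive} buyers. They run in polynomial time with demand queries and have the following guarantees.
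\begin{itemize}
\item For worst-case valuations, offline or in random arrival order, we obtain an $O(\log\log m)$-approximation. The best previous ratio was $O((\log\log m)^3)$ [Assadi--Kesselheim--Singla, SODA 2021]. The ratio $O(\log\log m)$ was known only for the smaller class of XOS valuations [Rubinstein--Singla, 2026].
\item For independent buyers in a fixed known order, we obtain the same ratio from a single sample of each distribution. This matches the ratio that D\"utting, Kesselheim, and Lucier (FOCS 2020) obtain with posted prices and known distributions.
\end{itemize}
The earlier prior-free mechanisms split the buyers into blocks and serve just one block. We serve many blocks, each in a separate market, and prove that one of two ways of forming the markets must work. The first is a uniformly random partition of the items, which we price using a resampling procedure. The second assigns each item to the run, among several independent runs of the price learner, that finds the highest price for it.
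\end{abstract}

{\footnotesize\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

In a combinatorial auction, a seller divides $m$ different items among $n$ buyers, each of whom has a private value for every bundle. The seller wants to maximize social welfare, the sum of the buyers' values for what they receive. The VCG mechanism does this truthfully but needs exponential communication. If incentives are ignored, polynomially many demand queries give a $2$-approximation for subadditive valuations, the standard model of buyers without complements~\cite{Fei09}. How closely an efficient truthful mechanism can approach this guarantee has been studied for two decades. Like most of that work, we require \emph{universal truthfulness}: honest behavior must be a dominant strategy for every outcome of the mechanism's coins.

\paragraph{Prior-free mechanisms.}
For XOS valuations, a subclass of the subadditive ones, a sequence of papers~\cite{DNS06,Dob07,KV12,Dob16,AS19,AKS21} reduced the approximation ratio to $O((\log\log m)^2)$. Rubinstein and Singla~\cite{RS26} recently brought it to $O(\log\log m)$. For subadditive valuations, the ratio went from $O(\sqrt m)$~\cite{DNS05} to $O(\log m\log\log m)$~\cite{Dob07}, and then to $O((\log\log m)^3)$, due to Assadi, Kesselheim, and Singla~\cite{AKS21}. That bound has remained the best known; see~\cite{MNP26}.

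The two classes differ in an essential way. An XOS buyer who can get each item of her bundle with constant probability gets a constant fraction of its value. This allows the item-by-item analysis of~\cite{RS26}. For a subadditive buyer, a random set that contains each item with probability $1/2$ can be worth only an $O(1/\log m)$ fraction of the bundle.\footnote{In the standard example, the items are the nonzero vectors of $\mathbb F_2^k$, and $v(S)$ is the least number of sets $\{x:\langle a,x\rangle=1\}$ that cover $S$. The grand bundle has value $k$. A random one of these sets has value $1$ and contains each item with probability at least $1/2$.} The analysis must therefore control how the available items are correlated.

\paragraph{Stochastic buyers and samples.}
When the valuations come from known independent distributions, item prices give ratio $2$ for XOS buyers~\cite{FGL15} and $O(\log\log m)$ for subadditive buyers~\cite{DKL20}. For XOS buyers, truthful $(2+\varepsilon)$-competitive mechanisms can be learned from polynomially many samples~\cite{DKLRS24}, and in fact from $O_\varepsilon(\log\log m)$ samples~\cite{RS26}. The latter paper also obtains ratio $O(\log\log m)$ from one sample. For subadditive buyers, Chawla and Dang~\cite{CD26} obtain a constant ratio from one sample by an allocation algorithm that does not address incentives.

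\subsection{Our Results}

Throughout, $\OPT$ is the optimal welfare and $\ALG$ is the welfare of the mechanism. Section~\ref{sec:model} specifies the model.

\begin{theorem}[Main theorem]\label{thm:main}
There is a universally truthful mechanism that, for every profile of subadditive valuations, satisfies
\[
\E[\ALG]\ \ge\ \Omega\!\left(\frac{\OPT}{\log\log m}\right).
\]
It runs in polynomial time, using $n$ value queries and $O(nm\log\log m)$ demand queries.
\end{theorem}

This improves the ratio of~\cite{AKS21} by a factor of order $(\log\log m)^2$. It closes the gap between the best known ratios for subadditive and XOS buyers. Every buyer who is served simply chooses a bundle at posted prices, so the mechanism also works online.

\begin{theorem}[Random order]\label{thm:ro}
The guarantees of Theorem~\ref{thm:main} hold for an online mechanism when the buyers arrive in uniformly random order.
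\end{theorem}

\begin{theorem}[Single sample]\label{thm:ss}
For independent subadditive buyers in any fixed known order, there is a polynomial-time universally truthful posted-price mechanism that uses one sample per buyer and satisfies $\E[\ALG]\ge\Omega(\E[\OPT]/\log\log m)$.
\end{theorem}

These theorems extend the offline, random-order, and single-sample results of~\cite{RS26} from XOS to all subadditive valuations, with the same asymptotic ratio. Theorem~\ref{thm:ss} matches the ratio of~\cite{DKL20} without knowing the distributions. Unlike theirs, our mechanism is not anonymous: it offers different items to different buyers.

\subsection{Further Related Work}

\noindent\textbf{Subadditive buyers without incentives.}
Correa and Cristi~\cite{CC23} proved a constant-factor prophet inequality for subadditive buyers, and MacRury et al.~\cite{MNP26} made it efficient. These papers compare a random vector with independent copies of itself, a device also used by Feldman, Fu, Gravin, and Lucier~\cite{FFGL13}. Our record markets are inspired by it.

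\noindent\textbf{Learning prices.}
The binary search in Section~\ref{sec:search}, and the use of subadditivity to add up its rounds, come from~\cite{AKS21}. Our analysis of it is different and does not need the prices of~\cite{DKL20}. From~\cite{RS26} we take the plan of running one learner per item for $O(\log\log m)$ rounds, with feedback obtained by simulation. Estimating the price scale from half of the buyers and mixing in a grand-bundle auction are standard~\cite{DNS06,Dob07,AKS21}.

\noindent\textbf{Noisy search and resampling.}
In place of the regret minimizer of~\cite{RS26}, we use the classical weighted-median rule for noisy binary search~\cite{BZ74}, with the usual multiplicative-weights analysis~\cite{LW94}. Our resampling sweep is one pass of a Gibbs sampler. Part~(b) of Lemma~\ref{lem:sweep} is a form of the sampling lemma of G\"artner and Welzl~\cite{GW01}.

\section{Model and Technical Overview}

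\subsection{Model}\label{sec:model}

The item set is $M=\{1,\dots,m\}$, with $m\ge4$. Each valuation $v_i$ is normalized, monotone, and subadditive, meaning that $v_i(S\cup S')\le v_i(S)+v_i(S')$. For prices $p$, write $p(S)=\sum_{j\in S}p_j$ and
\[
u_i(X,p):=\max_{S\subseteq X}\bigl(v_i(S)-p(S)\bigr).
\]
Fix an arbitrary \emph{reference order} on the buyers and a total order on the bundles.

An \emph{auction} is specified by a set $B$ of buyers, a \emph{market} $A\subseteq M$, and prices $p$. The buyers of $B$ come in the reference order. Each buys a utility-maximizing subset of what remains of $A$, with ties broken by the bundle order. Let $\Sold_{B,p}(A)$ be the set of items sold and $\Left_{B,p}(A):=A\setminus\Sold_{B,p}(A)$. The welfare $\Wel$ of a mechanism is its total buyer utility $\Util$ plus its revenue $\Rev$.

\paragraph{Oracle and sample access.}
As in~\cite{RS26}, we use value queries and tie-broken demand queries.\footnote{For values of bounded bit length, an ordinary demand oracle suffices. Adding $\eta2^j$ to the price of item $j$, for a small $\eta>0$ of polynomial bit length, breaks ties by a fixed bundle order. An item is excluded by giving it a prohibitive price.} Simulating an auction takes one demand query per buyer. In the random-order model, the mechanism knows $n$ and may query the valuation of any buyer who has arrived. In the single-sample model, it may query one profile drawn independently from the same product distribution as the real profile.

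\paragraph{Blocks and price grid.}
Set
\[
h:=\lceil\log_2(\log_2m+3)\rceil,\qquad N:=2^h-1,\qquad T:=8h,\qquad \theta:=\frac1{18h}.
\]
Each buyer independently receives a \emph{label}. She joins a set $\STAT$ with probability $1/2$, and each of the $9h$ \emph{blocks} $B_1,\dots,B_T,C_1,\dots,C_h$ with probability $\theta$. Buyers in $\STAT$ are never served. They determine the scale $\Gamma:=\max_{i\in\STAT}v_i(M)$, which is $0$ if $\STAT$ is empty. The price at \emph{level} $r$ is
\[
\pi_0:=0,\qquad \pi_r:=2^{r-1}\Gamma/m\quad(1\le r\le N).
\]
Since $N\ge\log_2m+2$, we have
\begin{equation}\label{eq:grid}
m\pi_1=\Gamma,\qquad \pi_N\ge2\Gamma,\qquad \pi_{r+1}\le\pi_1+2\pi_r\quad(0\le r<N).
\end{equation}

\paragraph{The mechanism at a glance.}
The mechanism runs one of three branches, chosen uniformly at random.
\begin{enumerate}[leftmargin=2em]
\item \emph{Random markets.} Split the items uniformly at random into $T$ markets. Block $B_t$ buys from the $t$-th market, at prices learned from $B_1,\dots,B_{t-1}$.
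\item \emph{Record markets.} Use $B_1,\dots,B_T$ only to construct $h$ disjoint markets. Block $C_t$ buys from the $t$-th market, at prices found by binary search on $C_1,\dots,C_{t-1}$.
\item \emph{Grand bundle.} Offer all of $M$ at price $\Gamma$ to the buyers outside $\STAT$.
\end{enumerate}
If $\Gamma=0$, the first two branches allocate nothing.

\subsection{Technical Overview}

The mechanism of~\cite{AKS21} runs about $h$ rounds of binary search on each item's price, with a fresh block of buyers in every round. Its analysis loses three factors of order $h$. One comes from serving a single block. Another arises because a buyer's value may be spread over all the rounds. The third is the loss in the target prices of~\cite{DKL20}. For XOS buyers, the third factor is absent and \cite{RS26} removes the second. We keep the second and remove the other two.

\paragraph{Idea 1: binary search in disjoint markets.}
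Target prices turn out to be unnecessary. When the search ends, each item has been left unsold in some round at a price at most twice one at which it sold, up to the bottom of the grid. So a buyer could assemble her whole optimal bundle from the leftovers of the $h$ rounds, at a cost covered by revenue.

Suppose we also had $h$ disjoint, identically distributed markets, each retaining a constant fraction of the optimum. We could then serve block $t$ in market $t$ and collect all $h$ rounds at once. Such markets need not exist, as additive buyers show.

\paragraph{Idea 2: random markets and a resampling sweep.}
Consider instead $T$ random markets of density $1/T$. With a suitable learner, each item either earns enough revenue or is, in a constant fraction of the rounds, affordable and unwanted by the current block. The leftovers of all the rounds should then together contain an \emph{independent} random subset of constant density. Such a subset does retain a constant fraction of any subadditive value.

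The difficulty is that whether an item sells depends on which other items are in the market, so the leftovers can have harmful correlations. We resample the market one item at a time, preserving both its distribution and its sold set. The learner's feedback on an item is then fixed \emph{before} the coin that decides whether it is left over. This ordering recovers independence.

\paragraph{Idea 3: record markets.}
For the last argument, the threshold that defines ``affordable'' must be fixed before the coins are tossed. We take it to be the highest price at which the item sells often in any of $h-1$ other, independent runs of the learner. The argument then misses only the items for which our run beats all the others. Each of the $h$ runs has such a set of items, and these sets are disjoint and identically distributed. If they have little value, Idea 2 succeeds. If they have much value, they are the markets that Idea 1 needs.

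\subsection{Preliminaries}\label{sec:prelim}

\begin{observation}\label{obs:basic}
Fix buyers $B$, a market $A$, and prices $p$.
\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item If $j\notin\Sold_{B,p}(A\cup\{j\})$, then $\Sold_{B,p}(A\cup\{j\})=\Sold_{B,p}(A\setminus\{j\})$.
\item If a buyer $i\notin B$ is added to the auction, her utility is at least $u_i(\Left_{B,p}(A),p)$.
\item If $Y$ contains each item independently with probability at least $1/k$, for an integer $k$, then $\E[v_i(O\cap Y)]\ge v_i(O)/k$ for every $O\subseteq M$.
\end{enumerate}
\end{observation}

\begin{proof}
For (a), induct over the buyers. Each buyer's choice in the larger market avoids $j$. It is therefore available in the smaller market, where it is again her first choice. For (b), the buyers before $i$ act as they did without her, so all of $\Left_{B,p}(A)$ is available to her. For (c), monotonicity lets us assume that the probability is exactly $1/k$. Split $O$ uniformly at random into $k$ parts. Each part is distributed as $O\cap Y$, and their values sum to at least $v_i(O)$.
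\end{proof}

\paragraph{Conventions for Sections~\ref{sec:search} and~\ref{sec:random}.}
Fix a valuation profile and an optimal allocation $(O_i)_i$. Let $i^*$ maximize $v_i(M)$, and put $g:=v_{i^*}(M)$. We may assume $g>0$.

In these two sections, and in the next lemma, we condition on the event $\mathcal E:=\{i^*\in\STAT\}$. Then $\Gamma=g$, and the other labels remain independent. By~\eqref{eq:grid}, no item ever sells at level $N$. Sums over buyers exclude $i^*$, so $\sum_iv_i(O_i)\ge\OPT-g$.

For $i\ne i^*$, we write $\E_{-i}$ for the expectation further conditioned on $i\in\STAT$, so that $i$ is in no block. This event has probability $1/2$, and hence
\begin{equation}\label{eq:two}
\E_{-i}[Z]\le2\,\E[Z]\qquad\text{for every random variable }Z\ge0.
\end{equation}

\begin{lemma}[Absent buyer]\label{lem:absent}
Suppose a block $D$ is offered a market $A$ at prices $p$, where $(A,p)$ is computed from $\Gamma$, the other blocks, and independent coins. For $i\ne i^*$, let $\Util_i$ be buyer $i$'s utility in this auction, which is zero if $i\notin D$. Then
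\[
\E[\Util_i]\ \ge\ \theta\cdot\E_{-i}\bigl[u_i(\Left_{D,p}(A),p)\bigr].
\]
\end{lemma}

\begin{proof}
Fix the coins and all labels except that of $i$. Moving $i$ from $\STAT$ to $D$ changes neither $\Gamma$ nor the other blocks, so it does not change $(A,p)$. She joins $D$ with probability $\theta$, and then Observation~\ref{obs:basic}(b) applies.
\end{proof}

\section{Binary Search in Disjoint Markets}\label{sec:search}

This section shows how to use any family of $h$ disjoint, identically distributed markets. We construct the family in Section~\ref{sec:random}.

\subsection{The Search}

The \emph{search on a market $X$} is the following simulation. Every item $j\in X$ starts with $(\mathrm{lo}_j,\mathrm{hi}_j)=(0,2^h)$. In round $t=1,\dots,h$, price item $j$ at level $(\mathrm{lo}_j+\mathrm{hi}_j)/2$ and simulate the auction of block $C_t$ on all of $X$. If $j$ sells, replace $\mathrm{lo}_j$ by this level. Otherwise replace $\mathrm{hi}_j$ by it. The prices in round $t$ depend only on $\Gamma$, $X$, and $C_1,\dots,C_{t-1}$.

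Given disjoint markets $M_1,\dots,M_h$, the \emph{search mechanism} offers $M_t$ to block $C_t$, for each $t$, at the round-$t$ prices of the search on $M_t$.

\subsection{Welfare of the Search Mechanism}

\begin{theorem}[Welfare in disjoint markets]\label{thm:search}
Let $M_1,\dots,M_h$ be disjoint markets computed from $\Gamma$, $B_1,\dots,B_T$, and independent coins. Suppose they are identically distributed conditional on the labels, and define
\begin{equation}\label{eq:xi}
\Xi:=\sum_i\E_{-i}\bigl[v_i(O_i\cap M_1)\bigr].
\end{equation}
Then the search mechanism satisfies $\E[\Wel]\ge\theta\,(\Xi-g)$.
\end{theorem}

The proof rests on a deterministic property of the search.

\begin{lemma}[Search certificate]\label{lem:cert}
In the search on $X$, let $q^t$ be the prices and $L_t$ the unsold set in round $t$. Let $\rho_j$ be the total revenue from item $j$ over the $h$ rounds, with $\rho_j=0$ for $j\notin X$. For every buyer $i$,
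\[
\sum_{t=1}^hu_i(L_t,q^t)\ \ge\ v_i(O_i\cap X)-\sum_{j\in O_i}(\pi_1+2\rho_j).
\]
\end{lemma}

\begin{proof}
Fix $j\in X$. At the end of the search, $\mathrm{hi}_j=\mathrm{lo}_j+1$. Nothing sells at level $N$, so $\mathrm{lo}_j\le N-1$ and $\mathrm{hi}_j\le N<2^h$. Thus $\mathrm{hi}_j$ was updated, and there is a round $t(j)$ in which $j$ was left unsold at level $\mathrm{hi}_j$.

Either $\mathrm{lo}_j=0$ or $j$ sold at level $\mathrm{lo}_j$ in some round. In both cases $\pi_{\mathrm{lo}_j}\le\rho_j$. By~\eqref{eq:grid}, $q^{t(j)}_j\le\pi_1+2\rho_j$.

The sets $S_t:=\{j\in O_i\cap X:t(j)=t\}$ partition $O_i\cap X$, and $S_t\subseteq L_t$. Sum the inequalities $u_i(L_t,q^t)\ge v_i(S_t)-q^t(S_t)$ over $t$ and use subadditivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
Let $q^t$, $L_t$, and $\rho_j$ refer to the full search on $M_1$. Conditional on the labels, $M_t$ is distributed as $M_1$. Hence the real auction of block $C_t$ is distributed as round $t$ of the search on $M_1$. In particular, $\E[\Rev]=\sum_j\E[\rho_j]$.

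Apply Lemma~\ref{lem:absent} to each block $C_t$, and then Lemma~\ref{lem:cert}:
\[
\E[\Util]\ \ge\ \theta\sum_i\sum_t\E_{-i}[u_i(L_t,q^t)]
\ \ge\ \theta\Bigl(\Xi-m\pi_1-2\sum_i\sum_{j\in O_i}\E_{-i}[\rho_j]\Bigr).
\]
The bundles $O_i$ are disjoint, so~\eqref{eq:two} bounds the last double sum by $2\E[\Rev]$. Since $m\pi_1=g$ and $4\theta\le1$, we get $\E[\Util]+\E[\Rev]\ge\theta(\Xi-g)$.
\end{proof}

\section{Learning Prices for Random Markets}\label{sec:random}

We now define the random-market branch and the record markets. We then show that this branch captures everything except the quantity $\Xi$ in Theorem~\ref{thm:search}.

\subsection{Sweeps, Weighted Medians, and Record Markets}

Let $\Rand$ be the distribution of a set that contains each item independently with probability $1/T$.

\begin{definition}[Sweep]
Given a block $B$ and prices $p$, draw $A\sim\Rand$. Then, for $j=1,\dots,m$, perform the following step on the current set $A$.
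\begin{itemize}[leftmargin=2em]
\item If $j\in\Sold_{B,p}(A\cup\{j\})$, set $y_j=1$ and leave $A$ unchanged. We call this a \emph{hit}.
\item Otherwise set $y_j=0$, a \emph{miss}, and toss a coin $c_j$ that equals $1$ with probability $1/T$. Replace $A$ by $A\cup\{j\}$ if $c_j=1$, and by $A\setminus\{j\}$ if $c_j=0$.
\end{itemize}
The sweep outputs the feedback vector $y$ and the final set $A^*$.
\end{definition}

\paragraph{The learner for one item.}
The learner keeps a weight for each level in $\{1,\dots,N\}$, initially $1$. In each round it posts the smallest level $r$ for which the levels up to $r$ carry at least half of the total weight. After a hit, it halves the weights of all levels at most $r$. After a miss, it halves the weights of all levels at least $r$.

After $T$ rounds, its \emph{floor} $\ell$ is the largest level $b\ge1$ such that at least $h$ rounds had a hit at a level at least $b$. If there is no such level, then $\ell=0$.

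\paragraph{Training runs.}
A \emph{training run} uses one learner per item. In round $t=1,\dots,T$, the posted levels define a price vector $p^t$. We sweep with $(B_t,p^t)$ and fresh coins, obtaining $y^t$ and a final set $A^t$. Learner $j$ receives $y^t_j$. The run produces prices $p^1,\dots,p^T$ and floors $(\ell_j)_{j\in M}$. The vector $p^t$ depends only on $\Gamma$, $B_1,\dots,B_{t-1}$, and the coins.

\begin{definition}[Random-market branch]
Perform one training run. Independently, assign each item to one of $T$ markets $R_1,\dots,R_T$, uniformly and independently. For each $t$, offer $R_t$ to block $B_t$ at prices $p^t$.
\end{definition}

\begin{definition}[Record markets]
Perform $h$ training runs on the same blocks with independent coins, obtaining floor vectors $\ell^1,\dots,\ell^h$. The \emph{record markets} are
\[
M_k:=\{j\in M:\ \ell^k_j>\ell^{k'}_j\text{ for all }k'\ne k\},\qquad k=1,\dots,h.
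\]
The \emph{record-market branch} runs the search mechanism on them.
\end{definition}

The record markets are disjoint. Conditional on the labels, the runs are independent and identically distributed, so the markets are identically distributed. Thus Theorem~\ref{thm:search} applies. From now on, $\Xi$ is defined by~\eqref{eq:xi} for these markets.

\subsection{Welfare of Random Markets}

\begin{theorem}[Welfare in random markets]\label{thm:random}
The random-market branch satisfies
\[
2\,\E[\Wel]\ \ge\ \theta\left(\frac{\OPT-g}{9}-\Xi-g\right).
\]
\end{theorem}

We use two lemmas whose proofs appear in Section~\ref{sec:missing}. The first relates a sweep to an auction in a random market.

\begin{lemma}[Sweep]\label{lem:sweep}
For every block $B$ and prices $p$, the sweep has the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item $A^*\sim\Rand$.
\item For every item $j$, $\ \Pr_{A\sim\Rand}[j\in\Sold_{B,p}(A)]=\E[y_j]/T$.
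\item If $y_j=0$ and $c_j=1$, then $j\in\Left_{B,p}(A^*)$.
\end{enumerate}
\end{lemma}

The second holds for every sequence of feedback, however it is generated.

\begin{lemma}[Weighted median]\label{lem:median}
Suppose a learner posts levels $r_1,\dots,r_T$, receives feedback $y^1,\dots,y^T$, and has floor $\ell$.
\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item $\sum_ty^t\pi_{r_t}\ge h\pi_\ell$.
\item For every level $b$ with $\ell<b\le N$, at least $h$ rounds have a miss at a level at most $b$.
\end{enumerate}
\end{lemma}

The next lemma is the central step. It shows that the leftovers of a training run and one record market together cover an independent random subset of constant density.

\begin{lemma}[Covering]\label{lem:cover}
Fix the labels and a buyer $i$. Consider the $h$ runs that define the record markets, and let $p^t$ and $A^t$ belong to run $1$. With expectations over the coins,
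\[
\sum_{t=1}^T\E\bigl[u_i(\Left_{B_t,p^t}(A^t),p^t)\bigr]
\ \ge\ \frac{v_i(O_i)}9-\E[v_i(O_i\cap M_1)]-\sum_{j\in O_i}\bigl(\pi_1+2h\,\E[\pi_{\ell^1_j}]\bigr).
\]
\end{lemma}

\begin{proof}
Condition on runs $2,\dots,h$, which are independent of run $1$, and define
\[
b_j:=1+\max_{k\ge2}\ell^k_j.
\]
There are no hits at level $N$, so every floor is at most $N-1$ and $b_j\le N$.

\emph{An independent random set.}
Call a toss of item $j$'s coin in run $1$ \emph{cheap} if $j$'s level in that round is at most $b_j$. Whether a toss takes place, and whether it is cheap, are both determined before its outcome.

We may therefore generate run $1$ as follows. Give each item its own stack of $T$ independent coins, each equal to $1$ with probability $1/T$. A cheap toss for $j$ reads the first unread coin in $j$'s stack. All other random choices use fresh coins. Conditional on everything read so far, each newly read coin is still $1$ with probability $1/T$. So the run has the correct distribution.

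Let $Y$ be the set of items that have a $1$ among the first $h$ coins of their stack, whether or not those coins are read. Each item belongs to $Y$ independently, with probability
\[
1-(1-1/T)^h\ \ge\ 1-e^{-1/8}\ >\ 1/9.
\]
By Observation~\ref{obs:basic}(c), $\E[v_i(O_i\cap Y)]\ge v_i(O_i)/9$.

\emph{Covering it by leftovers.}
If $j\notin M_1$, then $\ell^1_j<b_j$. By Lemma~\ref{lem:median}(b), item $j$ then has at least $h$ misses at levels at most $b_j$. Each of them causes a cheap toss. Hence every $j\in Y\setminus M_1$ has a cheap toss with outcome $1$.

Let $G_t$ consist of the items of $O_i$ whose first cheap toss with outcome $1$ occurs in round $t$. These sets are disjoint, and
\[
O_i\cap Y\ \subseteq\ (O_i\cap M_1)\cup G_1\cup\dots\cup G_T.
\]
Lemma~\ref{lem:sweep}(c) gives $G_t\subseteq\Left_{B_t,p^t}(A^t)$. Also, $p^t_j\le\pi_{b_j}$ for $j\in G_t$. By monotonicity and subadditivity,
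\[
\sum_tu_i(\Left_{B_t,p^t}(A^t),p^t)
\ \ge\ \sum_t\bigl(v_i(G_t)-p^t(G_t)\bigr)
\ \ge\ v_i(O_i\cap Y)-v_i(O_i\cap M_1)-\sum_{j\in O_i}\pi_{b_j}.
\]

\emph{The cost.}
By~\eqref{eq:grid}, $\pi_{b_j}\le\pi_1+2\sum_{k\ge2}\pi_{\ell^k_j}$. Take expectations over all the runs and use that they are identically distributed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Identify the branch's training run with run $1$ above. Conditional on the labels and on the training rounds before $t$, the prices $p^t$ are fixed. Under the same conditioning, both the real market $R_t$ and the final sweep set $A^t$ have distribution $\Rand$, the latter by Lemma~\ref{lem:sweep}(a).

\emph{Revenue.}
Lemmas~\ref{lem:sweep}(b) and~\ref{lem:median}(a) give
\begin{equation}\label{eq:rev}
\E[\Rev]\ =\ \frac1T\sum_j\sum_t\E[p^t_jy^t_j]\ \ge\ \frac18\sum_j\E[\pi_{\ell^1_j}].
\end{equation}

\emph{Utility.}
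Apply Lemma~\ref{lem:absent} to each block $B_t$, and replace $R_t$ by $A^t$ inside the expectation. Averaging Lemma~\ref{lem:cover} over the labels, conditional on $i\in\STAT$, then yields
\begin{align*}
\E[\Util]&\ \ge\ \theta\sum_i\sum_t\E_{-i}\bigl[u_i(\Left_{B_t,p^t}(A^t),p^t)\bigr]\\
&\ \ge\ \theta\Bigl(\frac{\OPT-g}9-\Xi-m\pi_1-2h\sum_i\sum_{j\in O_i}\E_{-i}[\pi_{\ell^1_j}]\Bigr).
\end{align*}
By~\eqref{eq:two}, \eqref{eq:rev}, and disjointness of the $O_i$, the last double sum is at most $16\,\E[\Rev]$. Since $m\pi_1=g$ and $32h\theta<2$, we obtain
\[
\E[\Util]+2\,\E[\Rev]\ \ge\ \theta\left(\frac{\OPT-g}9-\Xi-g\right).
\]
The left side is at most $2\,\E[\Wel]$.
\end{proof}

\subsection{Proofs of the Sweep and Median Lemmas}\label{sec:missing}

\begin{proof}[Proof of Lemma~\ref{lem:sweep}]
We omit the subscripts $B,p$.

For (a), suppose the current set $A$ has distribution $\Rand$ before step $j$, and condition on $A\setminus\{j\}$. This determines $A\cup\{j\}$ and hence $y_j$. The indicator of $j\in A$ is then either kept or replaced by a fresh coin. In both cases it equals $1$ with probability $1/T$. So every step preserves the distribution $\Rand$.

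For (b), an item $j$ lies in $\Sold(A)$ exactly when $j\in A$ and $j\in\Sold(A\cup\{j\})$. For $A\sim\Rand$ these two events are independent. The first has probability $1/T$. The second has probability $\E[y_j]$, because the set before step $j$ has distribution $\Rand$.

For (c), a step can change the set only after a miss, and then it moves between $A\cup\{j\}$ and $A\setminus\{j\}$. By Observation~\ref{obs:basic}(a), these two markets have the same sold set. Thus the sold set is constant throughout the sweep, and a miss on $j$ shows that it excludes $j$. If also $c_j=1$, then $j\in A^*$, since no later step changes the membership of $j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:median}]
Part (a) follows from the definition of the floor and $\pi_0=0$.

For (b), the levels at most $r_t$ carry at least half of the weight in round $t$, and so do the levels at least $r_t$. Each round therefore multiplies the total weight by at most $3/4$. Since $(3/4)^8<1/8$, the final total is at most
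\[
N(3/4)^{8h}\ <\ 2^h\cdot8^{-h}\ =\ 2^{-2h}.
\]
Hence the weight of $b$ is halved more than $2h$ times. Each halving is caused by a hit at a level at least $b$ or by a miss at a level at most $b$. As $b>\ell$, fewer than $h$ are of the first kind.
\end{proof}

\section{Completing the Main Theorem}\label{sec:main}

We no longer condition on $\mathcal E$. It remains to specify the third branch and combine the bounds.

Rank the buyers by $v_i(M)$, breaking ties by index. The \emph{grand-bundle branch} visits the buyers outside $\STAT$ in any order. It sells $M$ at price $\Gamma$ to the first one who outranks every buyer in $\STAT$. This is a posted price, with a rule for indifferent buyers that is fixed before they report.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $W_1$, $W_2$, and $W_3$ be the expected welfares of the random-market, record-market, and grand-bundle branches.

\emph{Welfare.}
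With probability at least $1/4$, the top-ranked buyer is outside $\STAT$ and the second-ranked buyer, if there is one, is inside. Then only the top-ranked buyer qualifies for the grand bundle. Hence $W_3\ge g/4$.

The event $\mathcal E$ has probability $1/2$ and welfare is nonnegative. So the conditional expectations in Theorems~\ref{thm:random} and~\ref{thm:search} are at most $2W_1$ and $2W_2$, respectively. Adding the two theorems cancels $\Xi$:
\[
4W_1+2W_2\ \ge\ \theta\left(\frac{\OPT-g}9-2g\right)\ =\ \frac{\OPT-19g}{162\,h}.
\]
Therefore
\[
\OPT\ \le\ 648h\,W_1+324h\,W_2+76\,W_3\ \le\ 648h\,(W_1+W_2+W_3)\ =\ 1944\,h\cdot\E[\ALG].
\]
This holds for every reference order, and $h=O(\log\log m)$.

\emph{Feasibility and truthfulness.}
Different blocks buy from disjoint markets, so the allocation is feasible. Fix all coins, including the labels and the branch. A buyer who is not served receives nothing and pays nothing, whatever she reports.

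In the first two branches, a buyer who is served takes part in exactly one real auction. Its market and prices depend only on $\STAT$ and on earlier blocks. The items remaining at her turn depend additionally only on earlier buyers in her own block. She chooses her bundle before she answers any simulation query, and those answers affect only later blocks. The third branch is a single posted price. Thus honest behavior is a dominant strategy in every case.

\emph{Complexity.}
Each buyer answers at most one value query, for $v_i(M)$. A sweep on $B_t$ simulates $m$ auctions, so a training run uses at most $mn$ demand queries. We perform at most $h$ training runs. The searches and real auctions use $O(hn)$ further demand queries. The learners' weights are powers of $1/2$ with exponent at most $T$, so the remaining computation is polynomial.
\end{proof}

\section{Single-Sample and Random-Order Consequences}

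Both results use two features of the mechanism. Its guarantee holds for every reference order, and a block's market and prices depend only on $\STAT$ and earlier blocks.

\subsection{One sample}

\begin{proof}[Proof of Theorem~\ref{thm:ss}]
Take the known arrival order as the reference order. Before any buyer arrives, draw the labels and the branch. Compute $\Gamma$, all markets, and all prices from the sample profile. When a real buyer in a served block arrives, offer her what remains of that block's market at that block's prices. The markets are disjoint, so it does not matter how the blocks are interleaved. No price depends on a real report, so the mechanism is universally truthful.

Fix the labels and coins, and consider a served block $D$. Its welfare depends on the real valuations of the buyers in $D$ and on the sample valuations of buyers outside $D$. By independence, this combined profile has the same distribution as the real profile. So the block has the same expected welfare as in the mechanism of Theorem~\ref{thm:main}, run on one random profile. The same argument covers the grand-bundle branch, with $D$ the set of all buyers outside $\STAT$. Summing over blocks gives $\E[\ALG]\ge\E[\OPT]/(1944h)$.
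\end{proof}

\subsection{Random order}

\begin{proof}[Proof of Theorem~\ref{thm:ro}]
Draw the sizes of $\STAT,B_1,\dots,B_T,C_1,\dots,C_h$ from the multinomial distribution given by the label probabilities. Fill these sets in this order as the buyers arrive, and let the buyers of a block shop in order of arrival. When a block begins, everything needed to compute its market and prices is available. The mechanism is thus online, and the truthfulness argument of Section~\ref{sec:main} is unchanged.

Conditional on the sizes, the assignment of buyers to labels is uniform, and the orders within the blocks are uniform and independent. The same is true for independent labels and an independent, uniformly random reference order. Averaging the welfare bound of Section~\ref{sec:main} over that order gives $\E[\ALG]\ge\OPT/(1944h)$.
\end{proof}

\end{document}
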